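\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\R}{{\mathbb R}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\FD}{{\mathsf{FD}}}
\newcommand{\LD}{{\mathsf{LD}}}
\newcommand{\Bad}{{\mathsf{Bad}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Riesz transforms in arbitrary codimension]{The measures with $L^2$-bounded Riesz transform and slowly decaying densities, in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

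\begin{abstract}
Let $1\le n<d$ be integers and let $\mu$ be a compactly supported measure in $\R^d$ whose densities $\theta_\mu(x,r)=\mu(B(x,r))/r^n$ are bounded by $1$. Assume that, on passing from a radius $R$ to a smaller radius $r$, the density can decrease at most by a factor $(R/r)^{o(1)}$ and can increase at most by a factor $A(R/r)^\alpha$, with $\alpha<1$. We prove that the $n$-dimensional Riesz transform of $\mu$ satisfies
$$\sup_{\ve>0}\|\RR_\ve\mu\|_{L^2(\mu)}^2+\|\mu\|\approx\int\!\!\int_0^\infty\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)+\|\mu\|.$$
For these measures, whose lower density may vanish everywhere, this extends to every codimension a theorem of D\k{a}browski and Tolsa. It also contains the recent solution of the David--Semmes problem in higher codimension.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $1\le n<d$ and put $K(z)=z/|z|^{n+1}$. The truncated $n$-dimensional Riesz transforms of a Radon measure $\mu$ in $\R^d$ are
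$$\RR_\ve\mu(x)=\int_{|x-y|>\ve}K(x-y)\,d\mu(y),\qquad \ve>0.$$
The operator $\RR_\mu$ is called bounded in $L^2(\mu)$ if the maps $f\mapsto\RR_\ve(f\mu)$ have uniformly bounded norms in that space. We write
$$\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad
\beta_{\mu,2}(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),$$
where $L$ runs over the affine $n$-planes. Balls are open, and $D=\diam(\supp\mu)$ is always assumed positive.

When $d=n+1$, D\k{a}browski and Tolsa \cite{DT}, \cite{To2} proved that the $L^2(\mu)$ norm of the Riesz transform controls the Jones--Wolff energy $\iint\beta_{\mu,2}^2\,\theta_\mu\,\frac{dr}r\,d\mu$. The planar case is due to Azzam and Tolsa \cite{AT}. The proof in codimension one depends on the maximum principle, as do the earlier works \cite{ENV} and \cite{NTV}. For $1<n<d-1$, even the case of AD-regular measures (the David--Semmes problem) was open until a recent manuscript of OpenAI \cite{OAI}, which shows that an AD-regular measure with bounded Riesz transform is uniformly rectifiable. See \cite{To3} for a survey.

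Here we obtain the energy estimate in every codimension, with no lower bound on the density. Call $\vphi:[1,\infty)\to[1,\infty)$ \emph{subpolynomial} if it is continuous and non-decreasing, and $\log\vphi(t)/\log t\to0$ as $t\to\infty$.

\begin{theorem}\label{teo1}
Let $A\ge1$, $0<\alpha<1$, and let $\vphi$ be subpolynomial. Let $\mu$ be a compactly supported Radon measure in $\R^d$ such that
\begin{equation}\label{eqgrow}
\theta_\mu(x,r)\le\theta_0\quad\text{for all $x\in\supp\mu$, $r>0$,}
\end{equation}
and
\begin{equation}\label{eqslow}
\frac1{\vphi(R/r)}\le\frac{\theta_\mu(x,r)}{\theta_\mu(x,R)}\le A\Big(\frac Rr\Big)^{\alpha}\quad\text{for all $x\in\supp\mu$, $0<r\le R\le2D$.}
\end{equation}
Then
$$\int\!\!\int_0^\infty\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)\le C\Big(\sup_{\ve>0}\|\RR_\ve\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|\Big),$$
where $C$ depends only on $n,d,A,\alpha,\vphi$.
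\end{theorem}

The opposite inequality is a theorem of Girela-Sarri\'on \cite{Gi}. Let $T$ be the operator given by an odd kernel whose derivatives of order $j=0,1,2$ are $O(|z|^{-n-j})$. Then every finite measure satisfying \eqref{eqgrow} fulfills
\begin{equation}\label{eqgir}
\sup_{\ve>0}\|T_\ve\mu\|_{L^2(\mu)}^2\lesssim\int\!\!\int_0^\infty\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)+\theta_0^2\,\|\mu\|.
\end{equation}
Localizing both estimates, we get a geometric characterization.

\begin{theorem}\label{teo2}
Let $\mu$ be a Radon measure in $\R^d$ satisfying \eqref{eqslow}. The following are equivalent.
\begin{itemize}
\item[(a)] $\RR_\mu$ is bounded in $L^2(\mu)$.
\item[(b)] Condition \eqref{eqgrow} holds for some $\theta_0$, and there is $C$ such that, for all balls $B$ centered in $\supp\mu$,
$$\int_B\int_0^{r(B)}\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)\le C\mu(B).$$
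\item[(c)] Every operator $T$ as in \eqref{eqgir} is bounded in $L^2(\mu)$.
\end{itemize}
\end{theorem}

\begin{rem}
The left inequality in \eqref{eqslow} says that the Assouad dimension of $\mu$ is at most $n$. The right one says that its lower dimension exceeds $n-1$; with $\alpha<1/2$ it is the pointwise condition discussed in the introduction of \cite{DT}.

AD-regular measures satisfy \eqref{eqslow}, and for them (b) is equivalent to uniform rectifiability \cite{DS}. So Theorem \ref{teo2} contains the theorems of \cite{NTV} and \cite{OAI}. On the other hand, \eqref{eqslow} allows
$$\theta_\mu(x,2^{-j})\approx\exp\big(-\dist(j,J)^{1/2}\big)\quad\text{at every point of $\supp\mu$,}$$
with $J=\{2,4,8,\dots\}$, say. Such a measure has positive upper density and zero lower density everywhere on its support.
\end{rem}

\begin{rem}
One expects Theorem \ref{teo1} to hold without \eqref{eqslow}, as it does in codimension one. We have not been able to prove this. So the problem for general measures is not settled here, and our results are new only for $d>n+1$. We do not treat Riesz kernels of non-integer homogeneity either.
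\end{rem}

Both theorems follow from a local estimate in which slow decay is not assumed, and its failure appears as an error term. It applies to all measures with dimensions strictly between $n-1$ and $n+1$, in the sense that for some $A\ge1$ and $0<\alpha<1$,
\begin{equation}\label{eqbase}
\frac1A\Big(\frac rR\Big)^\alpha\le\frac{\theta_\mu(x,r)}{\theta_\mu(x,R)}\le A\Big(\frac Rr\Big)^{\alpha}\quad\text{for all $x\in\supp\mu$, $0<r\le R\le2D$.}
\end{equation}
Given $\vphi$ and $\Lambda>1$, let $\FD_\Lambda$ (for ``fast decay'') be the set of pairs $(x,r)$, with $x\in\supp\mu$, such that
$$\theta_\mu(y,\rho')>\vphi(\rho'/\rho)\,\theta_\mu(y,\rho)$$
for some $y\in B(x,r)\cap\supp\mu$ and some $r/\Lambda<\rho<\rho'<r$.

\begin{theorem}[Main Theorem]\label{teomain}
Let $\mu$ satisfy \eqref{eqgrow} and \eqref{eqbase}, and let $\vphi$ be subpolynomial. There are $\Lambda$ and $C$, depending only on $n,d,A,\alpha,\vphi$, such that for any ball $B_0$ centered in $\supp\mu$ with radius $R_0\le D$,
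\begin{multline*}
\int_{B_0}\int_0^{R_0}\beta_{\mu,2}^2\,\theta_\mu\,\frac{dr}r\,d\mu\le C\sup_{\ve>0}\int_{8B_0}|\RR_\ve(\chi_{8B_0}\mu)|^2\,d\mu+C\theta_0^2\,\mu(B_0)\\
+C\int_{2B_0}\int_0^{R_0}\chi_{\FD_\Lambda}\,\theta_\mu^2\,\frac{dr}r\,d\mu.
\end{multline*}
\end{theorem}

Since only ratios of radii below $\Lambda$ enter the error term, Theorems \ref{teo1} and \ref{teo2} remain true with $\vphi(t)$ replaced by $t^\epsilon\vphi(t)$, for a small $\epsilon=\epsilon(n,d,A,\alpha,\vphi)>0$. To see this, apply the Main Theorem with $2\vphi$ and take $\epsilon\le\alpha/2$ with $\Lambda^\epsilon\le2$.

We now describe the proof. Its general plan is that of \cite{OAI}. One finds a flat ball inside any ball where the Riesz transform oscillates little. Then one propagates flatness to smaller scales, by dividing the normal coordinates by their size, using an energy estimate, and applying a Liouville theorem for $(-\Delta)^{1/2}$. Flat balls were obtained from touching points in \cite{To1}, and the use of reflectionless limits and of oscillation coefficients comes from \cite{NTV} and \cite{JN}. No result of these papers is needed below.

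Four points require new arguments.
\begin{itemize}
\item We measure the oscillation against test functions normalized in energy instead of in Lipschitz norm (Section \ref{sec2}). This makes the improvement of flatness \emph{linear} in the oscillation (Section \ref{sec5}), which is what produces the exact quadratic estimate.
\item At a touching point the density may blow up, so that bounds for truncated transforms give no information. We use instead a barrier for the Dirichlet form of the kernel $|z|^{-n-1}$ (Section \ref{sec3}).
\item A limit measure supported on an $n$-plane may a priori be singular. We exclude this by the F. and M. Riesz theorem (Section \ref{sec4}).
\item The final counting argument carries the weights $\theta_\mu^2$, so the density must not be lost along long flat ranges of scales. This is ensured by a Reifenberg type packing estimate (Section \ref{sec6}).
\end{itemize}

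Unless otherwise stated, the constants implicit in $\lesssim$ and $\approx$ depend only on $n,d,A,\alpha,\vphi$.

\section{The oscillation coefficients and the excess}\label{sec2}

From now on all measures satisfy \eqref{eqbase}, and we drop the subscript from $\theta_\mu$. For $B=B(x,r)$ we write $\theta(B)=\theta(x,r)$, and we set $k(z)=|z|^{-n-1}$. The left inequality in \eqref{eqbase} extends to all $R\ge r$, because $\theta(x,\cdot)$ decreases beyond $2D$. In particular $\mu$ is doubling. The right inequality shows that $\mu$ has no atoms. Summing over dyadic annuli we get, for $x\in\supp\mu$,
\begin{align}
\int_{B(x,\rho)}|x-y|^{1-n}\,d\mu(y)&\lesssim(\rho/r)^{1-\alpha}\,r\,\theta(x,r)&&\text{if $\rho\le r\le2D$,}\label{eqnear}\\
\int_{B(x,R)^c}k(x-y)\,d\mu(y)&\lesssim(r/R)^{1-\alpha}\,r^{-1}\theta(x,r)&&\text{if $R\ge r$.}\label{eqfar}
\end{align}

\subsection{The oscillation coefficients}
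Let $B=B(x,r)$ be centered in $\supp\mu$. For $y\in B$ put
$$W_B(y)=\int_{(2B)^c}\big(K(y-z)-K(x-z)\big)\,d\mu(z).$$
By \eqref{eqfar}, $|W_B|+r|\nabla W_B|\lesssim\theta(B)$ in $B$. For a real Lipschitz function $\psi$ with compact support in $B$, let
\begin{equation}\label{eqpair}
\langle\RR\mu,\psi\rangle_B=\frac12\iint_{2B\times2B}K(y-z)\big(\psi(y)-\psi(z)\big)\,d\mu(y)\,d\mu(z)+\int\psi\,W_B\,d\mu.
\end{equation}
The double integral converges absolutely by \eqref{eqnear}. By antisymmetry, the first term on the right equals $\lim_{\ve\to0}\int\psi\,\RR_\ve(\chi_{2B}\mu)\,d\mu$. If $\psi$ is supported in a smaller ball $B'\subset B$ with center $x'\in\supp\mu$, then directly from the definition
\begin{equation}\label{eqchange}
\langle\RR\mu,\psi\rangle_B-\langle\RR\mu,\psi\rangle_{B'}=\Big(\int_{2B\setminus2B'}K(x'-z)\,d\mu(z)+W_B(x')\Big)\int\psi\,d\mu.
\end{equation}
So the pairing does not depend on $B$ when $\int\psi\,d\mu=0$, and in that case we omit the subscript.

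Consider the energies
$$\EE_S(\psi)=\iint_{S\times S}|\psi(y)-\psi(z)|^2\,k(y-z)\,d\mu(y)\,d\mu(z),\qquad\EE=\EE_{\R^d}.$$
Since $k(y-z)\ge(2r)^{-n-1}$ on $B\times B$, we have the Poincar\'e inequality
\begin{equation}\label{eqpoinc}
\int_B|\psi-m_B\psi|^2\,d\mu\lesssim\frac{r^{n+1}}{\mu(B)}\,\EE_B(\psi)=\frac r{\theta(B)}\,\EE_B(\psi),
\end{equation}
where $m_B\psi$ is the $\mu$-mean of $\psi$ on $B$. We define
$$\omega(B)=\sup_\psi\frac{|\langle\RR\mu,\psi\rangle|^2}{\EE(\psi)},\qquad\Omega(x,r)=\Big(\frac{\omega(B)}{r\,\theta(B)\,\mu(B)}\Big)^{1/2},$$
where the supremum is over the Lipschitz functions with compact support in $B$ such that $\int\psi\,d\mu=0$ and $\EE(\psi)\ne0$. Note that $\omega(B)$ increases with $B$. We also put
$$\Omega_\Lambda=\Omega+\chi_{\FD_\Lambda},$$
which increases with $\Lambda$.

\begin{lemma}\label{lembessel}
For $\mu$ and $B_0$ as in the Main Theorem,
$$\int_{2B_0}\int_0^{R_0}\Omega^2\,\theta^2\,\frac{dr}r\,d\mu\lesssim\sup_{\ve>0}\int_{8B_0}|\RR_\ve(\chi_{8B_0}\mu)|^2\,d\mu+\theta_0^2\,\mu(B_0).$$
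\end{lemma}

\begin{proof}
Denote the right hand side by $M$ and assume that it is finite. Let $g\in L^2(\mu|_{4B_0})$ be the sum of $W_{4B_0}$ and a weak limit of $\RR_\ve(\chi_{8B_0}\mu)$ as $\ve\to0$. Then $\|g\|_2^2\lesssim M$, and $\langle\RR\mu,\psi\rangle=\int g\psi\,d\mu$ for every Lipschitz $\psi$ with zero mean supported in $4B_0$.

For $i\ge0$, let $\mathcal B_i$ be the family of balls of radius $2^{1-i}R_0$ centered at a maximal $2^{-i}R_0$-separated subset of $2B_0\cap\supp\mu$. Each family has bounded overlap, and by doubling the left hand side is at most
$$C\sum_i\sum_{B\in\mathcal B_i}\frac{\omega(B)\,\theta(B)}{r(B)}.$$
For each $B$ take any function $\psi_B$ admissible for $\omega(B)$, normalized by $\EE(\psi_B)=\theta(B)/r(B)$. It suffices to show that $\sum_B|\int g\psi_B\,d\mu|^2\lesssim\|g\|_2^2$. By duality, this amounts to $\|\sum_Bc_B\psi_B\|_2^2\lesssim\sum_Bc_B^2$ for finite sums.

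By \eqref{eqpoinc}, $\|\psi_B\|_2\lesssim1$. Suppose that $B\in\mathcal B_i$ meets $B'\in\mathcal B_j$, with $j\ge i$. As $\psi_{B'}$ has zero mean, \eqref{eqpoinc} and \eqref{eqbase} give
$$\Big|\int\psi_B\psi_{B'}\,d\mu\Big|^2\lesssim\frac{r(B')}{\theta(B')}\,\EE_{B'}(\psi_B)\lesssim2^{-(1-\alpha)(j-i)}\,\frac{\EE_{B'}(\psi_B)}{\EE(\psi_B)}.$$
The sum of this over $B'\in\mathcal B_j$ is $\lesssim2^{-(1-\alpha)(j-i)}$, and each $B'$ meets a bounded number of balls from $\mathcal B_i$. Hence, by Cauchy--Schwarz, the functions $\Psi_i=\sum_{B\in\mathcal B_i}c_B\psi_B$ satisfy
$$\Big|\int\Psi_i\Psi_j\,d\mu\Big|\lesssim2^{-(1-\alpha)|i-j|/2}\Big(\sum_{B\in\mathcal B_i}c_B^2\Big)^{1/2}\Big(\sum_{B\in\mathcal B_j}c_B^2\Big)^{1/2}.$$
Summing over $i,j$ finishes the proof.
\end{proof}

\subsection{The excess}
Let $\gamma=(1-\alpha)/2$. For $x\in\supp\mu$ and an $n$-plane $L$, we set
$$b_L(x,r)^2=\frac1{\mu(B(x,r))}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),\qquad e_L(x,r)=\sup_{R\ge r}\Big(\frac rR\Big)^\gamma b_L(x,R).$$
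The \emph{excess} is $e(x,r)=\min_Le_L(x,r)$, and $L(x,r)$ denotes a minimizing plane. Clearly $e\le1$ and
\begin{equation}\label{eqbetae}
\beta_{\mu,2}(x,r)^2\,\theta(x,r)\le e(x,r)^2\,\theta(x,r)^2.
\end{equation}
By doubling, for $x,x'\in\supp\mu$ and any $L$,
\begin{equation}\label{eqmove}
e_L(x',r')\approx e_L(x,r)\quad\text{if $|x-x'|\le10r$ and $r/2\le r'\le2r$.}
\end{equation}
The quantities $e$ and $\Omega_\Lambda$ are invariant under similarities of $\R^d$ and under multiplication of $\mu$ by constants.

We write $\pi_L$ for the orthogonal projection onto $L$ and $P_L$ for its linear part.

\begin{lemma}\label{lemplanes}
Let $x\in\supp\mu$, $r\le D$, and $b=b_L(x,r)+b_{L'}(x,r)$. If $b$ is small enough, then
$$\dist(x,L)\lesssim b^{2/(n+3)}\,r,\qquad\|P_L-P_{L'}\|\lesssim b,\qquad|\pi_L-\pi_{L'}|\lesssim b\,r\ \text{ in $B(x,10r)$.}$$
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $\mu(B(x,1))=1$. If $\dist(x,L)\ge2t$ with $t\le1$, then $b^2\ge t^2\mu(B(x,t))\gtrsim t^{n+3}$. This gives the first estimate.

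Let $p_0=\pi_L(x)$. Consider the affine map $\ell(p)=p-\pi_{L'}(p)$ on $L$, and put $M=|\ell(p_0)|+\|D\ell\|$. The other two estimates follow from $M\lesssim b$, which we now prove, assuming $M>0$. For $t<1/8$, the set $\{p\in L\cap B(p_0,1):|\ell(p)|\le tM\}$ lies within distance $8t$ of an $(n-1)$-plane. So the points $y\in B(x,1)$ with $\dist(y,L)\le t$ and $|\ell(\pi_Ly)|\le tM$ can be covered by $Ct^{1-n}$ balls of radius $t$. By \eqref{eqbase} their measure is $\lesssim t^{1-\alpha}$, and we fix $t$ so that it is at most $1/4$. If $b\le t/2$, Chebyshev's inequality then shows that $|\ell(\pi_Ly)|>tM$ on a subset of $B(x,1)$ of measure at least $1/2$. Since $|\ell(\pi_Ly)|\le\dist(y,L)+\dist(y,L')$, we obtain $tM\lesssim b$.
\end{proof}

\section{Reflectionless measures and the existence of flat balls}\label{sec3}

\subsection{Weak limits}
Let $\MM$ be the class of measures $\nu$ with unbounded support which satisfy \eqref{eqslow} and \eqref{eqbase} and are \emph{reflectionless}. This means that $\langle\RR\nu,\psi\rangle=0$ for every compactly supported Lipschitz $\psi$ with $\int\psi\,d\nu=0$. Weak convergence will refer to compactly supported continuous test functions. We fix a smooth radial function $\zeta$, compactly supported in $B(0,1)$, with $\chi_{B(0,1/2)}\le\zeta\le1$.

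\begin{lemma}\label{lemcomp}
Let $\mu_j$ satisfy \eqref{eqbase}, with $0\in\supp\mu_j$, $\mu_j(B(0,1))=1$, and $\diam(\supp\mu_j)\to\infty$. Then a subsequence converges weakly to a measure $\nu$ with unbounded support which satisfies \eqref{eqbase}. Along this subsequence the following holds.
\begin{itemize}
\item[(a)] Every point of $\supp\nu$ is a limit of points $y_j\in\supp\mu_j$, and every cluster point of such a sequence lies in $\supp\nu$.
\item[(b)] If $B$ is centered at $0$, $\nu(\partial(2B))=0$, and $\psi$ is Lipschitz with compact support in $B$, then $\langle\RR\mu_j,\psi\rangle_B\to\langle\RR\nu,\psi\rangle_B$.
\item[(c)] If $y_j\in\supp\mu_j$ and $y_j\to y$, then $\limsup_je_{\mu_j}(y_j,r)\lesssim e_\nu(y,r)$.
\item[(d)] Suppose that, for some $T_j\to\infty$, we have $\omega_{\mu_j}(B(0,T_j))\to0$ and $(0,T_j)\notin\FD_{T_j^2}(\mu_j)$. Then $\nu\in\MM$.
\end{itemize}
\end{lemma}

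\begin{proof}
By \eqref{eqbase}, the numbers $\mu_j(B(y,r))$ are bounded above and below when $y\in\supp\mu_j$ stays in a bounded set and $r$ is fixed. This gives a weak limit $\nu$ and (a). If $y_j\to y$, then $\mu_j(B(y_j,r))\to\nu(B(y,r))$ for all but countably many $r$. By left continuity in the radii, \eqref{eqbase} passes to $\nu$, and it forces $\nu$ to have infinite mass. Under the assumptions of (d), \eqref{eqslow} passes to $\nu$ in the same way.

In \eqref{eqpair}, the region $|y-z|<\rho$ contributes $O(\rho^{1-\alpha})$ and the region $|z|>R$ contributes $O(R^{\alpha-1})$, uniformly in $j$, by \eqref{eqnear} and \eqref{eqfar}. After removing these regions with continuous cutoffs, the integrals converge. This proves (b).

For (c), let $L$ be optimal for $e_\nu(y,r)$. By doubling it is enough to look at the radii $R=2^ir$. For each of them, the upper limit of $b_L(y_j,R)$ for $\mu_j$ is at most a constant times $b_L(y,2R)$ for $\nu$. Large values of $i$ are negligible, because $b_L(y_j,R)\le1+\dist(y_j,L)/R$.

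To finish (d), let $\int\psi\,d\nu=0$. Choose $a_j\to0$ so that $\psi_j=\psi-a_j\zeta$ has zero $\mu_j$-mean. The energies of $\psi_j$ with respect to $\mu_j$ are bounded, by \eqref{eqnear} and \eqref{eqfar}. So $\langle\RR\mu_j,\psi_j\rangle\to0$, and (b) yields $\langle\RR\nu,\psi\rangle=0$.
\end{proof}

For $x\in\supp\nu$, let $\nu_{x,r}(F)=\nu(x+rF)/\nu(B(x,r))$. Given $\nu\in\MM$, we denote by $\TT(\nu)$ the set of positive multiples of weak limits of sequences $\nu_{x_j,r_j}$, with arbitrary $x_j\in\supp\nu$ and $r_j>0$. By the lemma, $\TT(\nu)\subset\MM$. By (a) and a diagonal argument, $\TT(\sigma)\subset\TT(\nu)$ for $\sigma\in\TT(\nu)$.

Let $\nu\in\MM$ and let $B=B(x,r)$ be centered in $\supp\nu$. The linear map $\psi\mapsto\langle\RR\nu,\psi\rangle_B$ vanishes on the functions with zero mean. So there is $c_B\in\R^d$ such that
\begin{equation}\label{eqcB}
\langle\RR\nu,\psi\rangle_B=c_B\int\psi\,d\nu,\qquad|c_B|\lesssim\theta(B),
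\end{equation}
for all Lipschitz $\psi$ with compact support in $B$. The bound for $c_B$ follows by taking $\psi=\zeta((\cdot-x)/r)$ and using \eqref{eqnear}.

\subsection{Measures supported in a half-space}

\begin{lemma}\label{lemhalf}
Let $\nu\in\MM$, and let $v$ be a unit vector such that $0\in\supp\nu\subset\{y\cdot v\ge0\}$. Then some weak limit of measures $\nu_{0,r}$ is supported in $v^\perp$.
\end{lemma}

\begin{proof}
First we show that
\begin{equation}\label{eqbarrier}
\int_{B(0,R)}\frac{z\cdot v}{|z|^{n+1}}\,d\nu(z)\lesssim\theta(0,R)\quad\text{for all $R>0$.}
\end{equation}
By rescaling, we may assume that $R=1$ and $\nu(B)=1$, where $B=B(0,1)$. Let $g(y)=y\cdot v+|y|^2$, so that $g(y)\ge|y|^2$ on $\supp\nu$. For $0<t<1/4$ put $\psi=\zeta\,(t-g)_+$. On $\supp\nu$ this function equals $(t-g)_+$ and vanishes outside $B(0,\sqrt t)$. Also $\int\psi\,d\nu>0$. Since $g$ is quadratic,
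\begin{multline*}
\big(g(y)-g(z)\big)\big(\psi(y)-\psi(z)\big)\\
=(y-z)\cdot\big(\psi(y)\nabla g(y)-\psi(z)\nabla g(z)\big)-|y-z|^2\big(\psi(y)+\psi(z)\big).
\end{multline*}
We multiply by $\frac12k(y-z)$ and integrate on $2B\times2B$. By \eqref{eqcB}, applied to the components of $\psi\nabla g$, the first term on the right gives $\int\psi\,\nabla g\cdot(c_B-W_B)\,d\nu$. The second one is estimated by \eqref{eqnear}. Thus
$$\Big|\iint_{2B\times2B}\big(g(y)-g(z)\big)\big(\psi(y)-\psi(z)\big)\,k(y-z)\,d\nu\,d\nu\Big|\lesssim\int\psi\,d\nu.$$
On the other hand, $g-t=(g-t)_+-\psi$ on $\supp\nu$, and so there
$$-\big(g(y)-g(z)\big)\big(\psi(y)-\psi(z)\big)\ge\psi(y)\,(g(z)-t)_+.$$
Dividing by $\int\psi\,d\nu$, we deduce that
$$\int_{2B}\frac{(g(z)-t)_+}{(|z|+\sqrt t)^{n+1}}\,d\nu(z)\lesssim1.$$
Letting $t\to0$ we get \eqref{eqbarrier}.

Let $a(r)$ be the $\nu$-mean of $z\cdot v/r$ on $B(0,r)$. We claim that $\inf_ra(r)=0$. Otherwise, by Fubini and \eqref{eqbarrier}, there is some finite $C'$ such that
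$$I(R):=\int_0^R\theta(0,r)\,\frac{dr}r\le C'\,\theta(0,R)=C'R\,I'(R)\quad\text{for a.e. $R>0$.}$$
Then $\theta(0,r/2)\lesssim I(r)\le r^{1/C'}I(1)$ for $r\le1$. This contradicts the left inequality in \eqref{eqslow}, because $\vphi$ is subpolynomial.

Take $r_j$ with $a(r_j)\to0$. By doubling, if $T_j\to\infty$ slowly enough, then $a(Rr_j/T_j)\to0$ for each fixed $R$. So every weak limit of $\nu_{0,r_j/T_j}$ is supported in $v^\perp$.
\end{proof}

This is the only place where the subpolynomial growth of $\vphi$ is used in the proof of the Main Theorem.

\begin{lemma}\label{lemdim}
For each $\nu\in\MM$, the family $\TT(\nu)$ contains a measure supported in an $n$-plane. If $\nu$ itself is supported in an $n$-plane, then $\supp\nu$ is the whole plane.
\end{lemma}

\begin{proof}
Let $\sigma\in\MM$ be supported in a $j$-plane $L$. We can cover the part of $\supp\sigma$ in a unit ball by $Cr^{-j}$ balls of radius $r$, so \eqref{eqbase} gives $j\ge n-\alpha$, that is, $j\ge n$. If $\supp\sigma=L$, then a unit ball of $L$ contains $cr^{-j}$ disjoint balls of radius $r$, and \eqref{eqbase} gives $j\le n+\alpha$, that is, $j=n$.

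Suppose that $\supp\sigma\neq L$. Take $p\in L\setminus\supp\sigma$, a point $x\in\supp\sigma$ closest to $p$, and $v=(x-p)/|x-p|$. Then $(y-x)\cdot v\ge-|y-x|^2/(2|x-p|)$ on $\supp\sigma$. Hence any weak limit of $\sigma_{x,r}$ as $r\to0$ is supported in $(L-x)\cap\{y\cdot v\ge0\}$. By Lemma \ref{lemhalf}, $\TT(\sigma)$ contains a measure supported in a $(j-1)$-plane.

Starting from $j=d$, we can therefore lower the dimension until $j=n$. Since it cannot be lowered further, the second assertion follows too.
\end{proof}

\subsection{The flat balls}

\begin{lemma}\label{lemseed}
For each $\delta>0$ there are $m\ge1$, $\eta>0$, and $\Lambda_1>1$ with the following property. If $\mu$ satisfies \eqref{eqbase}, $x\in\supp\mu$, $r\le D$, and $\Omega_{\Lambda_1}(x,r)\le\eta$, then
$$e(x',2^{-l}r)\le\delta\quad\text{for some $x'\in B(x,r/2)\cap\supp\mu$ and some integer $1\le l\le m$.}$$
\end{lemma}

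\begin{proof}
Suppose that for each $j\ge2$ there is a counterexample $\mu^j,x_j,r_j$ with $m=\Lambda_1=j$ and $\eta=1/j$. Let $T_j\to\infty$ be powers of $2$ with $T_j^{n+3}\le j$, and let $\mu_j=(\mu^j)_{x_j,r_j/T_j}$. Then $(0,T_j)\notin\FD_{T_j^2}(\mu_j)$ and
$$\omega_{\mu_j}(B(0,T_j))\lesssim j^{-2}\,T_j^{n+1+2\alpha}\to0.$$
So a subsequence converges to some $\nu\in\MM$. By Lemmas \ref{lemdim} and \ref{lemcomp}(c), $e_\nu(y,\rho)$ takes arbitrarily small values with $y\in\supp\nu$, and by \eqref{eqmove} we may take $\rho$ to be a power of $2$. By Lemma \ref{lemcomp}(a) and (c), for suitable $y,\rho$ there are $y_j\in\supp\mu_j$ with $y_j\to y$ and $e_{\mu_j}(y_j,\rho)\le\delta$ for large $j$. Undoing the rescaling, we reach a contradiction.
\end{proof}

\section{The reflectionless measures supported in an $n$-plane}\label{sec4}

We will use the F. and M. Riesz theorem in the form due to Stein and Weiss \cite[Chapter VII, \S3]{St}: \emph{a finite signed measure in $\R^n$ whose $n$ classical Riesz transforms are finite measures is absolutely continuous.}

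\begin{lemma}\label{lemflat}
If $\nu\in\MM$ is supported in an $n$-plane, then $\nu$ is a constant multiple of the Lebesgue measure on that plane.
\end{lemma}

\begin{proof}
We identify the plane with $\R^n$, where $K$ is a multiple of the classical Riesz kernel. Convolutions with $K$ are understood in the principal value sense. By Lemma \ref{lemdim}, $\supp\nu=\R^n$.

Fix $B=B(0,R)$ and consider the distribution $U=K*(\chi_{2B}\nu)$. It is the limit as $r\to0$ of the functions $U_r(x)=\int_{2B\setminus B(x,2r)}K(x-z)\,d\nu(z)$. By \eqref{eqchange} and \eqref{eqcB},
\begin{equation}\label{eqUr}
U_r(x)=c_B-W_B(x)-c_{B(x,r)}\quad\text{for all $x\in\tfrac12B$ and $r<R/2$.}
\end{equation}
As $|c_{B(x,r)}|\lesssim\theta(x,r)$, the functions $U_r$ are bounded in $L^1(\frac12B,dx)$. So $U$ is a finite measure in $\frac12B$.

For $\xi\in C_c^\infty(\frac12B)$ we have
$$K*(\xi\nu)=\xi\,U+\int_{2B}K(\cdot-z)\big(\xi(z)-\xi(\cdot)\big)\,d\nu(z),$$
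and the last term is locally integrable. Subtract from $\xi\nu$ a function in $C_c^\infty(\R^n)$ with the same integral, and call the result $\sigma$. Then $K*\sigma$ is a locally finite measure and it is $O(|x|^{-n-1})$ at infinity. So it is a finite measure, and thus $\sigma$ is absolutely continuous. Since $R$ and $\xi$ are arbitrary, $\nu=f\,dx$ with $f\in L^1_{loc}(\R^n)$.

Let $x$ be a Lebesgue point of $f$. We claim that $c_{B(x,r)}\to0$ as $r\to0$. If $f(x)=0$, this follows from $\theta(x,r)\to0$. If $f(x)>0$, then $\theta(x,r)$ stays bounded and $\nu_{x,r}$ tends to a multiple of Lebesgue measure. Moreover,
$$c_{B(x,r)}=\theta(x,r)\,\frac{\langle\RR\nu_{x,r},\zeta\rangle_{B(0,1)}}{\int\zeta\,d\nu_{x,r}}.$$
By Lemma \ref{lemcomp}(b), the numerator tends to the same pairing for a multiple of Lebesgue measure, which vanishes because $K$ is odd and $\zeta$ is even. This proves the claim.

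The functions $\theta(\cdot,r)$ converge in $L^1_{loc}$, so they are locally uniformly integrable. Hence $c_{B(\cdot,r)}\to0$ in $L^1(\frac12B)$, and by \eqref{eqUr}
$$U=c_B-W_B\quad\text{in $\tfrac12B$.}$$

Finally we let $R\to\infty$, allowing constants to depend on $\nu$. We have $|c_B|\lesssim R^\alpha$ and $|W_B(x)|\lesssim R^{\alpha-1}|x|$. Let $\psi$ be a Schwartz function with zero integral, and let $\zeta_R=\zeta(2\,\cdot/R)$. These bounds give $\langle U,\zeta_R\psi\rangle\to0$. Also $\langle U,(1-\zeta_R)\psi\rangle\to0$, since $\|K*((1-\zeta_R)\psi)\|_\infty$ decays faster than any power of $R$. Therefore
$$\int_{B(0,2R)}K*\psi\,d\nu\to0.$$
Any function with Fourier transform in $C_c^\infty(\R^n\setminus\{0\})$ can be written as $\sum_iK_i*\psi_i$, with $\psi_i$ of the same type. So the Fourier transform of $\nu$ is supported at the origin, and $f$ is a polynomial. Since $\nu(B(0,R))\lesssim R^{n+\alpha}$, it is constant.
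\end{proof}

\section{The decay of the excess}\label{sec5}

Fix a number $q$ with $2^{-\gamma}<q<1$.

\begin{lemma}\label{lemdecay}
There are $\delta_1>0$, $C_1\ge1$, and an integer $N\ge1$ with the following property. If $\mu$ satisfies \eqref{eqbase}, $x\in\supp\mu$, $2^Nr\le D$, and $e(x,r)\le\delta_1$, then
\begin{equation}\label{eqdecay}
\max\Big(1,\frac{\theta(x,r/2)}{\theta(x,r)}\Big)\,e(x,r/2)\le q\,e(x,r)+C_1\,\Omega_{4^N}(x,2^Nr).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that for each $j$ there is a counterexample $\mu_j$ with $\delta_1=1/j$, $N=j$, and $C_1=T_j^{n+3}$, where $T_j=2^j$. We normalize so that $x=0$, $r=1$, and $\mu_j(B(0,1))=1$. We write $B_R=B(0,R)$ and $\ve_j=e_{\mu_j}(0,1)$.

By \eqref{eqmove}, the left hand side of \eqref{eqdecay} is $\lesssim\ve_j$. So $\ve_j>0$ and $\Omega_{T_j^2}(0,T_j)\lesssim\ve_jT_j^{-n-3}$. It follows that $(0,T_j)\notin\FD_{T_j^2}(\mu_j)$ for large $j$, and that
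\begin{equation}\label{eqsmall}
\ve_j^{-2}\,\omega_{\mu_j}(B_{T_j})\to0.
\end{equation}
After a rotation, an optimal plane for $\ve_j$ is $L_j=p_j+\R^n$, with $p_j\perp\R^n$. By Lemma \ref{lemplanes}, $p_j\to0$. Passing to a subsequence, $\mu_j$ converges to some $\nu\in\MM$ supported in $\R^n$. By Lemma \ref{lemflat}, $\nu$ is a multiple of Lebesgue measure. In particular,
\begin{equation}\label{eqratio}
\theta_{\mu_j}(0,1/2)/\theta_{\mu_j}(0,1)\to1.
\end{equation}

Write $y=\pi y+y^\perp$, with $\pi y\in\R^n$, and consider the normalized heights
$$h_j(y)=\frac{y^\perp-p_j}{\ve_j}.$$
By the definition of the excess, \eqref{eqbase}, and the identity $\gamma+\alpha-1=-\gamma$, for $R\ge1$ we have
\begin{equation}\label{eqh}
\int_{B_R}|h_j|^2\,d\mu_j\le R^{2+2\gamma}\mu_j(B_R),\qquad\int_{B_R^c}\frac{|h_j(z)|}{|z|^{n+2}}\,d\mu_j(z)\lesssim R^{-\gamma}.
\end{equation}

Let $\psi$ be Lipschitz, compactly supported in $B_{2R}$, with zero $\mu_j$-mean. Dividing the normal component of \eqref{eqpair} by $\ve_j$, we get
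\begin{align}\label{eqnormal}
\frac{\langle\RR\mu_j,\psi\rangle^\perp}{\ve_j}&=\frac12\iint_{B_{4R}\times B_{4R}}\big(h_j(y)-h_j(z)\big)\big(\psi(y)-\psi(z)\big)\,k(y-z)\,d\mu_j\,d\mu_j\\
&\quad+\int\psi(y)\int_{B_{4R}^c}\Big[h_j(y)\,k(y-z)+h_j(z)\big(k(z)-k(y-z)\big)\Big]d\mu_j(z)\,d\mu_j(y).\nonumber
\end{align}
Here we used the zero mean of $\psi$ to drop a term independent of $y$. By \eqref{eqsmall}, for fixed $R$ the left hand side is $o(1)\,\EE(\psi)^{1/2}$, uniformly in $\psi$. All energies in this proof are taken with respect to $\mu_j$.

\medskip\noindent{\bf Step 1: an energy estimate.}
We claim that
\begin{equation}\label{eqcacc}
\limsup_j\EE_{B_R}(h_j)<\infty\quad\text{for each $R\ge1$.}
\end{equation}
In this step constants may depend on $R$. Let $\xi=\zeta(\cdot/(2R))$, and let $w$ be a component of $h_j$ minus its mean with respect to $\xi^2\mu_j$. By \eqref{eqh}, $\int_{B_{4R}}w^2\,d\mu_j\lesssim1$. We use the corresponding component of \eqref{eqnormal} with $\psi=\xi^2w$. The second line of \eqref{eqnormal} is $O(1)$, by \eqref{eqfar} and \eqref{eqh}. In the first line we write
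$$\big(w(y)-w(z)\big)\big(\psi(y)-\psi(z)\big)=\big((\xi w)(y)-(\xi w)(z)\big)^2-w(y)w(z)\big(\xi(y)-\xi(z)\big)^2.$$
By \eqref{eqnear}, the last term contributes $O(1)$. By \eqref{eqnear} and \eqref{eqfar} we also have $\EE(\psi)\lesssim\EE_{B_{4R}}(\xi w)+1$. Consequently,
$$\EE_{B_{4R}}(\xi w)\lesssim1+o(1)\big(\EE_{B_{4R}}(\xi w)+1\big)^{1/2}.$$
This energy is finite because $w$ is Lipschitz, and so \eqref{eqcacc} follows.

\medskip\noindent{\bf Step 2: the limit height is affine.}
By \eqref{eqh} and Cauchy--Schwarz, along a subsequence $h_j\mu_j\to h\nu$ weakly, where $\int_{B_R}|h|^2\,d\nu\le R^{2+2\gamma}\nu(B_R)$ for $R\ge1$.

Let $\psi\in C_c^\infty(B_{2R})$ with $\int\psi\,d\nu=0$. We apply \eqref{eqnormal} to $\psi-a_j\zeta$, where $a_j\to0$ is chosen to get zero $\mu_j$-mean. The left hand side tends to $0$. By Cauchy--Schwarz, \eqref{eqcacc}, and \eqref{eqnear}, the region $|y-z|<\rho$ contributes $O(\rho^\gamma)$ to the right hand side. By \eqref{eqfar} and \eqref{eqh}, the region $|z|>T$ contributes $O(T^{-\gamma})$. Both bounds are uniform for large $j$. If we remove these regions with continuous radial cutoffs, what remains converges, by the weak convergence of $\mu_j$ and $h_j\mu_j$. Letting afterwards $\rho\to0$ and $T\to\infty$, we obtain
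$$\int_{\R^n}h\,\mathcal L\psi\,dy=0,\qquad\text{where }\ \mathcal L\psi(y)=\mathrm{pv}\!\int_{\R^n}\big(\psi(y)-\psi(z)\big)\,k(y-z)\,dz.$$

The operator $\mathcal L$ is a positive multiple of $(-\Delta)^{1/2}$. For a Schwartz function $\psi$ with zero integral, $(1+|y|)^{n+2}|\mathcal L\psi(y)|$ is bounded by a Schwartz seminorm of $\psi$. Since $(1+|y|)^{-n-2}h$ is integrable, the identity above extends to all such $\psi$. Any function with Fourier transform in $C_c^\infty(\R^n\setminus\{0\})$ is of the form $\mathcal L\psi$, and so $h$ is a polynomial. As $\gamma<1$, it is affine, and $|h(y)|\lesssim1+|y|$.

\medskip\noindent{\bf Step 3: strong convergence.}
Let $u_j=h_j-h\circ\pi$. Then $u_j\mu_j\to0$ weakly, and the $L^2(\mu_j)$ norms and the energies of $u_j$ are bounded on each ball. Given $R\ge1$ and $0<\rho<1$, cover $\overline{B_R}\cap\R^n$ by finitely many balls $\Delta$ of radius $\rho$, centered in that set, with bounded overlap. By Lemma \ref{lemcomp}(a), they cover $B_R\cap\supp\mu_j$ for large $j$. We have $\mu_j(\Delta)\to\nu(\Delta)\approx\rho^n$. Also $\int_\Delta u_j\,d\mu_j\to0$, because $\nu(\partial\Delta)=0$ and the $u_j$ are bounded in $L^2$. So \eqref{eqpoinc} gives
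$$\limsup_j\int_{B_R}|u_j|^2\,d\mu_j\lesssim\rho\,\limsup_j\EE_{B_{2R}}(u_j).$$
As $\rho$ is arbitrary, $\int_{B_R}|u_j|^2\,d\mu_j\to0$.

\medskip\noindent{\bf Step 4: the new plane.}
Let $L_j'=\{y:y^\perp=p_j+\ve_jh(\pi y)\}$, so that $\dist(y,L_j')\le\ve_j|u_j(y)|$. Fix $T>1$. By Step 3, $b_{L_j'}(0,R)=o(\ve_j)$ uniformly for $1/2\le R\le T$. For $R>T$, \eqref{eqh} gives $b_{L_j'}(0,R)\le\ve_j(R^\gamma+C)$. Hence
$$\limsup_j\frac{e_{\mu_j}(0,1/2)}{\ve_j}\le2^{-\gamma}(1+CT^{-\gamma}).$$
For $T$ large this is less than $q$. Together with \eqref{eqratio}, it shows that \eqref{eqdecay} holds for large $j$, which is a contradiction.
\end{proof}

\section{A packing estimate for flat stopping balls}\label{sec6}

The next lemma belongs to the circle of ideas around Reifenberg's theorem. The maps $\sigma_i$ and the quadratic gain in their distortion are the usual ones; see David and Toro \cite{DaT}. Since we only need a packing bound, we can compose them from small to large scales, and no surface has to be constructed.

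\begin{lemma}\label{lempack}
There is $\delta_2>0$ with the following property. Let $\mu$ satisfy \eqref{eqbase}, let $r_0\le D$ and $r_i=2^{-i}r_0$, and let $F\subset\supp\mu$ be contained in a ball of radius $r_0/2$. Suppose that each $y\in F$ is given an integer $i(y)\ge0$ such that
$$\sum_{i=0}^{i(y)}e(y,r_i)^2\le\delta_2^2,$$
and that the balls $B(y,r_{i(y)})$, $y\in F$, are disjoint. Then $\sum_{y\in F}r_{i(y)}^n\lesssim r_0^n$.
\end{lemma}

\begin{proof}
We may assume that $F$ is finite. Write $e_i(y)=e(y,r_i)$, $L_i(y)=L(y,r_i)$, and $F_i=\{y\in F:i(y)\ge i\}$. By \eqref{eqmove} and Lemma \ref{lemplanes}, if $y\in F_i$, $y'\in F$, and $|y-y'|\le10r_i$, then
\begin{equation}\label{eqclose}
\|P_{L'}-P_{L_i(y)}\|+r_i^{-1}\sup_{B(y,10r_i)}|\pi_{L'}-\pi_{L_i(y)}|\lesssim e_i(y)\quad\text{for $L'=L_i(y'),\ L_{i+1}(y')$.}
\end{equation}
Let $X_i$ be a maximal $r_i$-separated subset of $F_i$. Take smooth functions $\xi_a\ge0$, $a\in X_i$, supported in $B(a,4r_i)$, with $|\nabla\xi_a|\lesssim1/r_i$, whose sum is $1$ on the $2r_i$-neighborhood of $F_i$. Put
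$$\sigma_i=\sum_{a\in X_i}\xi_a\,\pi_{L_i(a)}.$$

Fix $y\in F_i$. Abbreviate $e=e_i(y)$, $L=L_i(y)$, $P=P_L$, and $P^\perp=I-P$, and use the subscript $a$ for the projections associated with $L_i(a)$. By \eqref{eqclose},
\begin{equation}\label{eqsig0}
|\sigma_i-\pi_L|\lesssim e\,r_i\quad\text{in $B(y,2r_i)$.}
\end{equation}
In the same ball,
$$D\sigma_i(z)w=\sum_a\xi_a(z)\,P_aw+\sum_a\big(\nabla\xi_a(z)\cdot w\big)\big(\pi_a(z)-\pi_L(z)\big).$$
Thus $|P^\perp D\sigma_i(z)w|\lesssim e|w|$. For the relevant $a$ we have $\|PP_a^\perp\|\lesssim e$, and so
$$|PP_aw-Pw|\lesssim e\,|P_a^\perp w|,\qquad|P(\pi_a(z)-\pi_L(z))|=|P(\pi_a(z)-z)|\lesssim e\,\dist(z,L_i(a)).$$
Suppose now that $z,z'\in B(y,2r_i)$ lie within distance $\lambda r_i$ of $L$, and that $w=z-z'$ satisfies $|P^\perp w|\le\lambda|w|$. Integrating along the segment $[z',z]$, we find that $w^*=\sigma_i(z)-\sigma_i(z')$ satisfies
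\begin{equation}\label{eqsig1}
|P^\perp w^*|\le C_2\,e\,|w|,\qquad|w^*|\ge\big(1-C_2(e+\lambda)^2\big)|w|,
\end{equation}
with $C_2$ independent of $\lambda$.

For $y\in F$, set $z_{i(y)}(y)=\sigma_{i(y)}(y)$, and $z_i(y)=\sigma_i(z_{i+1}(y))$ for $0\le i<i(y)$. If $\delta_2$ is small, then
\begin{equation}\label{eqzi}
|z_i(y)-y|\le r_i/10,\qquad\dist(z_i(y),L_i(y))\lesssim e_i(y)\,r_i.
\end{equation}
Indeed, for $i=i(y)$ this follows from \eqref{eqsig0} and the first estimate in Lemma \ref{lemplanes}. For smaller $i$ it follows by induction, since \eqref{eqclose} and \eqref{eqsig0} give $|z_i(y)-z_{i+1}(y)|\lesssim e_i(y)r_i$.

Take two different points $y,y'\in F$, and let $l\ge0$ be such that $r_l/2<|y-y'|\le r_l$. By disjointness, $l\le\min(i(y),i(y'))$. Put $w_i=z_i(y)-z_i(y')$. By \eqref{eqzi} and \eqref{eqclose}, we have $|w_l|\ge|y-y'|/2$, and the estimate
\begin{equation}\label{eqangle}
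|P_{L_i(y)}^\perp w_i|\le C_3\,e_i(y)\,|w_i|
\end{equation}
holds for $i=l$, with some $C_3\ge2C_2$. Suppose that it holds for $i+1\le l$. By \eqref{eqclose} and \eqref{eqzi}, we can apply \eqref{eqsig1} to $z_{i+1}(y)$ and $z_{i+1}(y')$ with $\lambda\lesssim e_i(y)$. We get
$$|w_i|\ge\big(1-Ce_i(y)^2\big)|w_{i+1}|\ge|w_{i+1}|/2,$$
and then \eqref{eqangle} holds for $i$. Multiplying these inequalities, we obtain $|w_0|\ge|y-y'|/4$ if $\delta_2$ is small enough.

Fix $y_0\in F$ and let $P_0=P_{L_0(y_0)}$. By \eqref{eqangle} and \eqref{eqclose},
$$|P_0z_0(y)-P_0z_0(y')|\ge\frac{|y-y'|}8\ge\frac{r_{i(y)}+r_{i(y')}}8.$$
So the $n$-dimensional disks with centers $P_0z_0(y)$ and radii $r_{i(y)}/8$ are disjoint. They lie in a disk of radius $2r_0$, and the lemma follows.
\end{proof}

\section{The proof of the Main Theorem}\label{sec7}

Let $\delta_1,C_1,N$ be as in Lemma \ref{lemdecay}. Let $\delta>0$ be a small constant, to be fixed below. Take $m,\eta,\Lambda_1$ from Lemma \ref{lemseed} for this $\delta$, and set $\Lambda=\max(\Lambda_1,4^N)$. Fix $t\in(R_0/2,R_0]$ and write, for $i\ge0$,
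$$r_i=2^{-i}t,\qquad e_i(y)=e(y,r_i),\qquad\Theta_i(y)=\theta(y,r_i),\qquad O_i(y)=\Omega_\Lambda(y,r_i).$$
We also put
$$S=\sum_{i\ge0}\int_{2B_0}O_i^2\,\Theta_i^2\,d\mu+\theta_0^2\,\mu(B_0),\qquad\Bad_i=\{x\in B_0\cap\supp\mu:e_i(x)>\delta_1\}.$$

\subsection{The packing of the non-flat balls}

\begin{lemma}\label{lembad}
We have $\displaystyle\sum_{i\ge N}\int_{\Bad_i}\Theta_i^2\,d\mu\lesssim S$.
\end{lemma}

\begin{proof}
The points where $O_i>\eta$ contribute at most $\eta^{-2}S$. Let $X_i$ be a maximal $r_i$-separated subset of $\Bad_i\cap\{O_i\le\eta\}$. By doubling, it is enough to prove that
\begin{equation}\label{eqgoal}
\sum_{i\ge N}\sum_{x\in X_i}\Theta_i(x)^2\,\mu(B(x,r_i))\lesssim S.
\end{equation}
By \eqref{eqmove}, there is $c_0\in(0,1)$ such that
\begin{equation}\label{eqnotflat}
e_i(y)>c_0\,\delta_1\quad\text{for all $x\in X_i$ and $y\in B(x,r_i)\cap\supp\mu$.}
\end{equation}

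Fix $i\ge N$ and $x\in X_i$. Lemma \ref{lemseed} provides an index $i'\in(i,i+m]$ and a ball $B'=B(x',r_{i'}/2)\subset B(x,r_i)$, centered in $\supp\mu$, with $e_{i'}(x')\le\delta$. For $y\in B'\cap\supp\mu$, let $j(y)$ be the least $j\ge i'$ such that
$$\sum_{l=i'}^{j}O_{l-N}(y)^2>\delta^2,$$
and let $j(y)=\infty$ if there is no such $j$. We denote by $J_{i,x}(y)$ the set of integers $l$ with $i'\le l\le j(y)$.

By \eqref{eqmove}, $e_{i'}(y)\lesssim\delta$. By Lemma \ref{lemdecay}, $e_{l+1}(y)\le q\,e_l(y)+C_1O_{l-N}(y)$ as long as $e_l(y)\le\delta_1$. So, for small $\delta$, induction and Young's inequality give
$$\sum_{l\in J_{i,x}(y)}e_l(y)^2\le C_4\,\delta^2,$$
where $C_4$ does not depend on $\delta$ or $\Lambda$. We fix $\delta$ so that, in addition, $C_4\delta^2\le\min(\delta_2,c_0\delta_1)^2$. In particular,
\begin{equation}\label{eqisflat}
e_l(y)\le c_0\,\delta_1\quad\text{for all $l\in J_{i,x}(y)$.}
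\end{equation}

Next we show that, for most $y$, the density does not become small in this range. For $\tau>0$, let $\LD$ be the set of points $y\in B'\cap\supp\mu$ such that $\Theta_l(y)\le\tau\,\Theta_i(x)$ for some $l=l(y)\in J_{i,x}(y)$. By the $5r$-covering theorem, there is $F\subset\LD$ such that the balls $B(y,r_{l(y)})$, $y\in F$, are disjoint and their dilates by $5$ cover $\LD$. Lemma \ref{lempack}, with initial radius $r_{i'}$, gives
$$\mu(\LD)\lesssim\tau\,\Theta_i(x)\sum_{y\in F}r_{l(y)}^n\lesssim\tau\,\Theta_i(x)\,r_{i'}^n\le\tau\,\mu(B(x,r_i)).$$
By doubling, $\mu(B')\gtrsim\mu(B(x,r_i))$, as $m$ is now fixed. So we can fix $\tau$ in such a way that $G_{i,x}=(B'\cap\supp\mu)\setminus\LD$ satisfies
\begin{equation}\label{eqG}
\mu(G_{i,x})\gtrsim\mu(B(x,r_i)).
\end{equation}

Let $y\in G_{i,x}$. If $J_{i,x}(y)$ is finite, then by the definition of $j(y)$, and since $\Theta_l\approx\Theta_{l-N}$,
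\begin{equation}\label{eqpay}
\Theta_i(x)^2\le\frac1{\tau^2\delta^2}\sum_{l\in J_{i,x}(y)}O_{l-N}(y)^2\,\Theta_l(y)^2\lesssim\sum_{l\in J_{i,x}(y)}O_{l-N}(y)^2\,\Theta_{l-N}(y)^2.
\end{equation}
If $J_{i,x}(y)$ is infinite, we just use $\Theta_i(x)\le\theta_0$.

It remains to control the overlap. Fix $y$ and consider the pairs $(i,x)$ such that $y\in G_{i,x}$. For each $i$ there is a bounded number of them. Let $(i_1,x_1)$ and $(i_2,x_2)$ be two such pairs with $i_2>i_1+m$. By \eqref{eqnotflat} and \eqref{eqisflat}, $i_2\notin J_{i_1,x_1}(y)$. As this interval starts before $i_2$, it also ends before $i_2$. So it is finite and disjoint from $J_{i_2,x_2}(y)$. Thus the intervals $J_{i,x}(y)$ have bounded overlap, and only a bounded number of them are infinite. By \eqref{eqpay},
$$\sum_{(i,x):\,y\in G_{i,x}}\Theta_i(x)^2\lesssim\sum_{l\ge0}O_l(y)^2\,\Theta_l(y)^2+\theta_0^2.$$
All the sets $G_{i,x}$ are contained in $2B_0$. Integrating over this ball and using \eqref{eqG}, we obtain \eqref{eqgoal}.
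\end{proof}

\subsection{The end of the proof}
Let $u_i=\Theta_i\,e_i$. For $i\ge N$, on $B_0\cap\supp\mu$ we have
$$u_{i+1}\le q\,u_i+C\,O_{i-N}\,\Theta_{i-N}+2^n\,\Theta_i\,\chi_{\Bad_i}.$$
Outside $\Bad_i$ this follows from \eqref{eqdecay}, and on $\Bad_i$ from $e_{i+1}\le1$ and $\Theta_{i+1}\le2^n\Theta_i$. Moreover, $u_i\le\theta_0$ for all $i$. Since $q<1$, Young's inequality and Lemma \ref{lembad} yield
$$\sum_{i\ge0}\int_{B_0}e_i^2\,\Theta_i^2\,d\mu\lesssim S.$$
We integrate this with respect to $dt/t$ on $(R_0/2,R_0]$ and get
$$\int_{B_0}\int_0^{R_0}e^2\,\theta^2\,\frac{dr}r\,d\mu\lesssim\int_{2B_0}\int_0^{R_0}\big(\Omega^2+\chi_{\FD_\Lambda}\big)\,\theta^2\,\frac{dr}r\,d\mu+\theta_0^2\,\mu(B_0).$$
The Main Theorem now follows from \eqref{eqbetae} and Lemma \ref{lembessel}.\qed

\subsection{Proof of Theorems \ref{teo1} and \ref{teo2}}
Condition \eqref{eqslow} implies \eqref{eqbase}, with a larger constant $A$ depending on $\vphi$. It also implies that $\FD_\Lambda$ contains no pair $(x,r)$ with $r\le D$. So the error term in the Main Theorem vanishes. If $D<\infty$, the radii $r>D$ are harmless, because
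$$\int_D^\infty\beta_{\mu,2}(x,r)^2\,\theta(x,r)\,\frac{dr}r\le\int_D^\infty\frac{\|\mu\|^2}{r^{2n}}\,\frac{dr}r\lesssim\theta_0^2.$$
Theorem \ref{teo1} follows by covering $\supp\mu$ with a bounded number of balls of radius $D$.

We turn to Theorem \ref{teo2}. Assume (a). Since $\mu$ has no atoms, the boundedness of $\RR_\mu$ implies \eqref{eqgrow}; see \cite[Part III, Proposition 1.4]{Da}. It also bounds the first term on the right hand side of the Main Theorem by a multiple of $\mu(8B_0)\lesssim\mu(B_0)$. So (b) holds.

Assume (b), and let $B$ be centered in $\supp\mu$. Applying \eqref{eqgir} to $\chi_B\mu$, we get $\sup_\ve\int_B|T_\ve(\chi_B\mu)|^2\,d\mu\le C\mu(B)$. As $\mu$ is doubling and has polynomial growth, the $T1$ theorem \cite{NTrV} gives (c). Finally, (a) is a particular case of (c).\qed

\end{document}
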